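\documentclass[a4paper,12pt,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[marginratio=1:1,height=597pt,width=460pt,tmargin=117pt]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_{p}}
\newcommand{\Fp}{\mathbb{F}_{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\title[Infinitely many supersingular representations]{On the number of supersingular modulo $p$ representations of a $p$-adic reductive group}
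\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that a reductive group over a finite extension of $\Qp$ has infinitely many irreducible admissible supersingular mod $p$ representations with any given central character, unless every non-compact simple factor of its simply connected cover is $SL_{2}(\Qp)$. In particular, this holds for $GL_{n}(\Qp)$ for all $n\geq 3$ and all $p$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$, a finite extension $F$ of $\Qp$, and an algebraic closure $k$ of $\Fp$. The classification of the irreducible admissible $k$-representations of a reductive group over $F$ was reduced to that of the supersingular ones by Barthel and Livn\'e for $GL_{2}$ (\cite{BL94}), by Herzig for $GL_{n}$ (\cite{Her11}), and by Abe, Henniart, Herzig and Vign\'eras in general (\cite{AHHV}). Breuil showed that $GL_{2}(\Qp)$ has finitely many supersingular representations with a given central character, and matched them with irreducible Galois representations (\cite{Bre03}). Breuil and Pa\v sk\=unas then discovered that $GL_{2}(F)$ has infinitely many when $F\neq\Qp$ is unramified and $p>2$ (\cite{BP12}). This was extended by Schein to some ramified fields, and by Sheth to all $F$ with residue field larger than $\Fp$, for $p>3$ (\cite{Sch}, \cite{She}). The same technique led Le, and Ghate and Sheth, to non-admissible irreducible representations (\cite{Le19}, \cite{GS20}, see also \cite{GLS23}, \cite{Hua}, \cite{LS}).

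Much less is known in higher rank. Herzig, Kozio\l{} and Vign\'eras proved that supersingular representations exist (\cite{HKV}). Feng, Lee, Li, McDonald and Reddy proved that certain universal supersingular modules of $GL_{n}(F)$ have infinite length, by finding infinitely many principal series among their subquotients (\cite{FLLMR}). As far as we know, it has remained open, already for $GL_{3}(\Qp)$, whether the supersingular representations with a given central character are finite in number. We answer this question for all groups and all primes.

\begin{theorem}\label{main}
Let $\mathbf{G}$ be a connected reductive group over $F$, and let $\zeta$ be a smooth $k^{\times}$-valued character of the center of $G=\mathbf{G}(F)$. The following are equivalent.
\begin{enumerate}
\item Up to isomorphism, $G$ has only finitely many irreducible admissible supersingular $k$-representations with central character $\zeta$.
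\item The adjoint group of $\mathbf{G}$ is anisotropic, or $F=\Qp$ and all its isotropic simple factors are isomorphic to $PGL_{2}$.
\end{enumerate}
\end{theorem}

An irreducible $n$-dimensional continuous $k$-representation of $\mathrm{Gal}(\overline{F}/F)$ is induced from a tame character over the unramified extension of degree $n$. So only finitely many have a given determinant, and we obtain the following.

\begin{corollary}
Let $n\geq 2$ and $(n,F)\neq(2,\Qp)$. There is no finite-to-one map from the supersingular representations of $GL_{n}(F)$ to the irreducible $n$-dimensional continuous $k$-representations of $\mathrm{Gal}(\overline{F}/F)$ under which the central character determines the determinant.
\end{corollary}

Representations of $p$-adic groups will be smooth and $k$-linear. A \emph{supersingular} representation is an irreducible admissible one which is not a subquotient of the parabolic induction of an irreducible admissible representation of a proper Levi subgroup. This agrees with the definition by Hecke operators (\cite{AHHV}). Since $F$ has characteristic $0$, subquotients of admissible representations are admissible. A non-zero admissible representation has an irreducible subrepresentation. A central element acts locally finitely on an admissible representation, and it has only finitely many eigenvalues, because each eigenspace meets the invariants of a fixed open pro-$p$ subgroup.

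\emph{Until the last proof of the paper, $\mathbf{G}$ is simply connected, absolutely almost simple and isotropic.} Let $Z$ be the finite center of $G$. Fix a maximal split torus $\mathbf{S}$ and a minimal parabolic subgroup $B$ containing it. Let $W$ be the relative Weyl group, $\Delta$ the set of simple roots, and $U_{\alpha}$ the root subgroup of $\alpha$, which includes that of $2\alpha$. Dimensions of groups are taken over $\Qp$. Write $\alpha^{\perp}$ for the set of simple roots orthogonal to $\alpha$. For $I\subseteq J\subseteq\Delta$, let $P_{I}=M_{I}N_{I}$ be the standard parabolic subgroup attached to $I$, and let $\Ind_{I}^{J}$ be parabolic induction from $M_{I}$ to $M_{J}$. We write $P^{\alpha}=M^{\alpha}N^{\alpha}$ for $P_{\Delta\sm\alpha}$ and $W^{\alpha}$ for the Weyl group of $M^{\alpha}$. Put
\[
\Lambda:=\{\lambda(p^{p-1}):\lambda\in X_{*}(\mathbf{S})\},\qquad \Lambda_{I}:=\{t\in\Lambda:\beta(t)=1\text{ for all }\beta\in I\}.
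\]
Then $\Lambda_{I}$ is central in $M_{I}$, and every character $\mathbf{S}(F)\to\Fp^{\times}$ is trivial on $\Lambda$. Fix a generator $t_{\alpha}$ of $\Lambda_{\Delta\sm\alpha}\cong\Z$. Its stabilizer in $W$ is $W^{\alpha}$. Let $\cX$ be the torus $\Hom(\Lambda,k^{\times})$.

We use the classification in the following form (\cite{AHHV}, Theorems 1--3 and Part VI, see also \cite{AHV}, Section 2). An irreducible admissible representation $\pi$ of $M_{J}$ is a subquotient of $\Ind_{I}^{J}\sigma$ for a unique pair $(I,\sigma)$ with $\sigma$ a supersingular representation of $M_{I}$. We call this pair the \emph{support} of $\pi$, put $I(\pi):=I$, and write $\omega_{\pi}$ for the character by which $\Lambda_{I}$ acts on $\sigma$. Thus $\Lambda_{J}$ acts on $\pi$ by $\omega_{\pi}$. Let $M'_{\beta}$ be the group generated by $U_{\beta}$ and $U_{-\beta}$, and put
\[
\Delta(\sigma):=I\cup\{\beta\in\Delta\sm I:\sigma\text{ is trivial on }M_{\emptyset}\cap M'_{\beta}\}.
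\]
The set $\Delta(\sigma)\sm I$ is orthogonal to $I$. For $I\subseteq L\subseteq\Delta(\sigma)$, there is a unique extension $e_{L}(\sigma)$ of $\sigma$ to $M_{L}$ which is trivial on $M'_{\beta}$ for all $\beta\in L\sm I$, and it embeds in $\Ind_{I}^{L}\sigma$. The representation $\Ind_{I}^{\Delta}\sigma$ has finite length. Each of its irreducible subquotients has the form
\begin{equation}\label{class}
\Ind_{\Delta(\sigma)}^{\Delta}X,\quad\text{with $X$ a quotient of }\Ind_{L}^{\Delta(\sigma)}e_{L}(\sigma)\text{ for some }I\subseteq L\subseteq\Delta(\sigma).
\end{equation}

The constructions for $GL_{2}(F)$ use diagrams, and so depend on the building being a tree. What we retain from \cite{BP12} and \cite{GS20} is the idea of looking at the supersingular representation that accompanies the principal series attached to a \emph{reducible} Galois representation. We show that an admissible representation whose Jacquet modules vanish, and which has a generic principal series as a subquotient, also has a supersingular subquotient $\pi$. Moreover, a coordinate of the parameter of the principal series is among the finitely many eigenvalues of the $t_{\alpha}$ on the groups $H_{1}(N^{\alpha},\pi)$ (Theorem \ref{sub}). For split groups over $\Qp$, the decisive point is that adjacent simple reflections do not commute. This step is a variant of Hauseux's non-existence theorem for certain chains of principal series (\cite{Hau19}), which goes back to a conjecture of Breuil and Herzig (\cite{BrH}). As in \cite{HKV}, our admissible representations are spaces of functions on $\Gamma\backslash G$ for cocompact lattices $\Gamma$. We prove by a congruence between traces that the parameters of the principal series in these spaces are Zariski dense (Theorem \ref{dense}). For $GL_{n}$, such parameters are varied by means of Galois representations in \cite{FLLMR}.

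\section{Homology of unipotent radicals}

Our admissible representations need not have finite length. The next lemma makes up for this.

\begin{lemma}\label{dev}
Let $\mathcal{F}$ be a half-exact functor between categories of smooth representations which commutes with filtered colimits, and let $V$ be admissible. Then every irreducible subquotient $\tau$ of $\mathcal{F}(V)$ is a subquotient of $\mathcal{F}(\pi)$ for some irreducible subquotient $\pi$ of $V$.
\end{lemma}

\begin{proof}
Every non-zero quotient of $V$ has an irreducible subrepresentation. So $V$ has a continuous well-ordered increasing filtration with irreducible graded pieces. The representations without $\tau$ as a subquotient are closed under subquotients, extensions and filtered colimits. The lemma follows by transfinite induction.
\end{proof}

Taking $\mathcal{F}=\Ind_{I}^{J}$, we obtain a fact that we use repeatedly:
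\begin{itemize}
\item[(S)] If $X$ is admissible, every irreducible subquotient of $\Ind_{I}^{J}X$ has the same support as some irreducible subquotient of $X$.
\end{itemize}

Let $N$ be the group of points of a unipotent algebraic group over $\Qp$. Suppose that it is a closed normal subgroup of a $p$-adic Lie group $P$, and let $X$ be a representation of $P$. We write $H_{0}(N,X)=X_{N}$ and $H_{1}(N,X)$ for the homology of $N$ as an abstract group. These functors commute with filtered colimits. Since $N$ is divisible, $H_{1}(N,X)=0$ if $N$ acts trivially on $X$. For a normal subgroup $N'$ of $N$, there is an exact sequence
\begin{equation}\label{HS}
H_{0}(N/N',H_{1}(N',X))\to H_{1}(N,X)\to H_{1}(N/N',H_{0}(N',X))\to 0.
\end{equation}

The space $H_{1}(N,X)$ is the colimit of the $H_{1}(N_{0},X_{0})$, where $N_{0}\subseteq N$ is a compact open subgroup and $X_{0}\subseteq X$ is finite dimensional and $N_{0}$-stable. A $1$-cocycle $N_{0}\to X_{0}^{\vee}$ restricts to a homomorphism on the kernel $N_{1}$ of the action. It therefore vanishes on the open subgroup $N_{2}$ generated by the $p$-th powers in $N_{1}$. Hence $H_{1}(N_{0},X_{0})=H_{1}(N_{0}/N_{2},X_{0})$. This shows that $P$ acts smoothly on $H_{1}(N,X)$, and that $H_{1}(N_{0},X_{0})$ is dual to the continuous cohomology group $H^{1}(N_{0},X_{0}^{\vee})$. Poincar\'e duality for $N_{0}$ now gives, up to a twist by a character,
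\begin{equation}\label{PD}
H_{1}(N,X)\cong\varinjlim_{N_{0}}H^{\dim N-1}(N_{0},X),
\end{equation}
where the transition maps are corestrictions.

When $P=MN$ is a parabolic subgroup of a reductive group, \eqref{PD} identifies $H_{1}(N,X)$, up to a twist, with the cohomology in degree $-1$ of Heyer's derived Jacquet module (\cite{Hey}, Theorem B). Its cohomology in degree $0$ is $X_{N}$. If $X$ is an admissible representation of the reductive group, this is a bounded complex whose hypercohomology over a torsion-free open pro-$p$ subgroup of $M$ is finite dimensional (\cite{Hey}, Theorem C). Such a complex has admissible cohomology, as one sees by induction starting from the lowest degree. Thus \emph{$H_{0}(N,X)$ and $H_{1}(N,X)$ are admissible representations of $M$}. This goes back to Emerton (\cite{EmII}). In particular, (S) shows that the proper Jacquet modules of a supersingular representation vanish.

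Write $\ind$ for compactly supported smooth induction. If $P'$ is a closed subgroup of $P$ containing $N$ and $X$ is a representation of $P'$, then
\begin{equation}\label{stalk}
H_{i}(N,\ind_{P'}^{P}X)=\ind_{P'}^{P}H_{i}(N,X)\qquad(i=0,1).
\end{equation}
Indeed, $N$ commutes with multiplication by $C_{c}^{\infty}(P'\backslash P)$. So the left side is a non-degenerate module over this algebra with a compatible smooth $P$-action. It is therefore compactly induced from its stalk at the base point (\cite{BZ}, Sections 1 and 2). This stalk is $H_{i}(N,X)$, since a stalk is a filtered colimit of direct summands.

The following is the part of the geometrical lemma of Hauseux and Heyer (\cite{Hau18}, \cite{HeyG}) that we need. We include a proof.

\begin{lemma}\label{geom}
Let $\alpha\in\Delta$, $N=N^{\alpha}$ and $L\subseteq\Delta$, and let $X$ be a representation of $M_{L}$. Then
\[
H_{0}(N,\Ind_{L}^{\Delta}X)=\Ind_{L\sm\alpha}^{\Delta\sm\alpha}H_{0}(N\cap M_{L},X).
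\]
Every irreducible subquotient of $H_{1}(N,\Ind_{L}^{\Delta}X)$ is a subquotient of one of
\begin{enumerate}
\item[(a)] $\Ind_{L\sm\alpha}^{\Delta\sm\alpha}H_{1}(N\cap M_{L},X)$,
\item[(b)] $\Ind_{L'}^{\Delta\sm\alpha}\big(\delta\otimes(X_{N_{L'}\cap M_{L}})^{s_{\alpha}}\big)$, where $L'=L\cap\alpha^{\perp}$ and $\delta:M_{L'}\to\Fp^{\times}$ is a smooth character.
\end{enumerate}
The term \textup{(b)} is present only if $\alpha\notin L$ and $\dim U_{\alpha}=1$.
\end{lemma}

\begin{proof}
Put $P=P^{\alpha}$, $M=M^{\alpha}$ and $Q=P_{L}$. For $w\in W$ of minimal length representing a double coset $QwP$, put $Q_{w}=M\cap w^{-1}Qw$ and $N_{w}=N\cap w^{-1}Qw$. The Bruhat decomposition gives a finite $P$-stable filtration of $\Ind_{L}^{\Delta}X$ with graded pieces
\[
\ind_{Q_{w}N}^{P}Y_{w},\qquad Y_{w}:=\ind_{Q_{w}N_{w}}^{Q_{w}N}X^{w},
\]
the piece with $w=1$ being a quotient. By \eqref{stalk}, the homology of such a piece is $\Ind_{Q_{w}}^{M}H_{i}(N,Y_{w})$. For $w=1$, we have $H_{i}(N,Y_{1})=H_{i}(N\cap M_{L},X)$ by \eqref{HS}, because $N\cap N_{L}$ acts trivially on $Y_{1}=X$.

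Let $w\neq 1$. The codimension $d_{w}$ of $N_{w}$ in $N$ is the sum of the $\dim U_{\gamma}$ over the indivisible roots $\gamma>0$ with $w\gamma<0$. As $d_{w}>0$, there is a normal $\Qp$-algebraic subgroup $N'\supseteq N_{w}$ of $N$ with $N/N'\cong\Qp$. Put $Y'=\ind_{N_{w}}^{N'}X^{w}$. By \eqref{stalk},
\[
H_{i}(N',Y_{w})=C_{c}^{\infty}(\Qp)\otimes H_{i}(N',Y').
\]
We have $H_{0}(\Qp,C_{c}^{\infty}(\Qp))=0$, since the characteristic function of a ball is a sum of $p$ translates of one function. By \eqref{PD}, $H_{1}(\Qp,C_{c}^{\infty}(\Qp))$ is the colimit of the spaces $C_{c}(\Qp/p^{-n}\Z_{p})$ under summation along fibres. This is a line, and it is defined over $\Fp$. So \eqref{HS} gives $H_{0}(N,Y_{w})=0$ and $H_{1}(N,Y_{w})\cong H_{0}(N',Y')$. If $d_{w}\geq 2$, the last space vanishes by the same argument applied to $N'$.

If $d_{w}=1$, then $w$ is a simple reflection. By minimality, $w=s_{\alpha}$ and $\alpha\notin L$, and we have $\dim U_{\alpha}=1$. In this case $Q_{w}=M\cap P_{L'}$, and $N'=N_{w}$ acts on $X^{w}$ through $N_{L'}\cap M_{L}$. We obtain (b), with $\delta$ the action on the line above.
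\end{proof}

In particular, $(\Ind_{\Delta\sm\alpha}^{\Delta}X)_{N^{\alpha}}=X$, naturally in $X$. We can now follow supports through $H_{1}$.

\begin{proposition}\label{key}
Let $\pi$ be an irreducible admissible representation of $G$, let $\alpha\in\Delta$, and let $\tau$ be an irreducible subquotient of $H_{1}(N^{\alpha},\pi)$.
\begin{enumerate}
\item If $\alpha\in I(\pi)$, then $I(\tau)\subseteq I(\pi)\sm\alpha$ and $\omega_{\tau}$ extends $\omega_{\pi}$.
\item If $\alpha\notin I(\pi)$, then $I(\tau)=I(\pi)\subseteq\alpha^{\perp}$ and $\omega_{\tau}=s_{\alpha}\omega_{\pi}$. If moreover $\dim U_{\alpha}>1$, then $\omega_{\tau}=\omega_{\pi}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(I,\sigma)$ be the support of $\pi$. Put $N=N^{\alpha}$, $J=\Delta(\sigma)$, and $Y_{L}=\Ind_{L}^{\Delta}e_{L}(\sigma)$ for $I\subseteq L\subseteq J$. By \eqref{class}, there is an exact sequence $0\to Y'\to Y_{L}\to\pi\to 0$ induced from $M_{J}$. Here $Y'$ has finite length, and each of its constituents is again a quotient of some $Y_{L_{1}}$. Consider
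\[
H_{1}(N,Y_{L})\to H_{1}(N,\pi)\to H_{0}(N,Y')\to H_{0}(N,Y_{L}).
\]
If $\alpha\notin J$, the short exact sequence is induced from $M^{\alpha}$, so the last map is injective. Hence, after changing $L$ if necessary, $\tau$ is a subquotient of $H_{i}(N,Y_{L})$ with $i\in\{0,1\}$, and with $i=1$ if $\alpha\notin J$. We apply Lemma \ref{geom} to $X=e_{L}(\sigma)$.

Suppose that $\tau$ occurs in the term (b). Then $\alpha\notin I$ and $\dim U_{\alpha}=1$. The proper Jacquet modules of $\sigma$ vanish, so $I\subseteq\alpha^{\perp}$ and $X_{N_{L'}\cap M_{L}}=e_{L'}(\sigma)$. Thus $\tau$ has support $(I,\delta\otimes\sigma^{s_{\alpha}})$. Since $\delta$ is trivial on $\Lambda$, (2) holds.

Otherwise, $\tau$ is a subquotient of $\Ind_{L\sm\alpha}^{\Delta\sm\alpha}H$, where $H=H_{i}(N\cap M_{L},e_{L}(\sigma))$. Assume that $\alpha\notin I$. As $L\sm I$ is orthogonal to $I$, the group $N\cap M_{L}$ acts trivially on $e_{L}(\sigma)$. This forces $i=0$, so $\alpha\in J\sm I$ and $H=e_{L\sm\alpha}(\sigma)$. Thus $\tau$ has support $(I,\sigma)$, and $I\subseteq\alpha^{\perp}$. Since $s_{\alpha}$ has a representative in $M'_{\alpha}$, and $\Lambda$ normalizes $M'_{\alpha}$,
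\begin{equation}\label{comm}
t\cdot s_{\alpha}(t)^{-1}\in M_{\emptyset}\cap M'_{\alpha}\quad\text{for all }t\in\Lambda.
\end{equation}
Therefore $s_{\alpha}\omega_{\pi}=\omega_{\pi}=\omega_{\tau}$, and (2) holds again.

Finally, assume that $\alpha\in I$. Then $N\cap M_{L}=N\cap M_{I}$. The group $N_{I\sm\alpha}\cap M_{L\sm\alpha}$ is generated by root subgroups of roots in the span of $L\sm I$. It commutes with $N\cap M_{I}$ and acts trivially on $e_{L}(\sigma)$, so it acts trivially on $H$. Hence $H$ embeds in $\Ind_{I\sm\alpha}^{L\sm\alpha}H_{i}(N\cap M_{I},\sigma)$. The inducing representation is admissible, and $\Lambda_{I}$ acts on it by $\omega_{\pi}$. Now (1) follows from (S).
\end{proof}

\section{Principal series in a tower of lattices}

The group $G$ has a discrete cocompact subgroup (\cite{BoH}). Such a subgroup is finitely generated and linear in characteristic $0$, so it is residually finite and virtually torsion-free. Fix a torsion-free discrete cocompact subgroup $\Gamma$, and let $\Omega(\Gamma)$ be the space of locally constant functions $\Gamma\backslash G\to k$, with $G$ acting by right translation.

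For a compact open subgroup $K$, the restriction of $\Omega(\Gamma)$ to $K$ is a finite sum of copies of $C^{\infty}(K)$. So $\Omega(\Gamma)$ is admissible. Its restriction to the infinite pro-$p$ group $N_{0}=K\cap N^{\alpha}$ is a sum of copies of $C^{\infty}(N_{0})$, and $N_{0}$ has no non-zero invariant $k$-valued measure. Hence
\begin{equation}\label{cusp}
\Omega(\Gamma)_{N^{\alpha}}=0\quad\text{for all }\alpha\in\Delta.
\end{equation}

To find principal series in these spaces we need two lemmas. The first is a form of the congruence behind the integral logarithm of Oliver and Taylor (\cite{Oli}, Chapter 6). Our use of traces over a group ring is in the spirit of Bass (\cite{Bas}).

Let $\cO$ be the ring of Witt vectors of $k$, and write $[a]$ for the Teichm\"uller lift of $a\in k$. For a finite group $\Sigma$, let $\mathcal{C}(\Sigma)$ be the free $\cO$-module on the conjugacy classes of elements of order prime to $p$. Define $\Tr:M_{h}(\cO[\Sigma])\to\mathcal{C}(\Sigma)$ by adding the diagonal entries and sending each $g\in\Sigma$ to the class of its prime-to-$p$ part. Then $\Tr(AA')=\Tr(A'A)$.

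\begin{lemma}\label{cong}
If $A\in M_{h}(\cO[\Sigma])$ is nilpotent modulo $p$, then $\Tr(A^{p^{m}})\equiv 0\pmod{p^{m+1}}$ for all $m\geq 0$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the Frobenius-semilinear bijection of $\mathcal{C}(\Sigma)$ taking the class of $g$ to that of $g^{p}$. We claim that, for every matrix $A$,
\[
\Tr(A^{p^{i+1}})\equiv\Phi\Tr(A^{p^{i}})\pmod{p^{i+1}}.
\]
Modulo $p^{i+1}$, we can write $A$ as a finite sum, with repetitions, of monomials $[a]gE$, where $g\in\Sigma$ and $E$ is a matrix unit. A product $u$ of monomials is a monomial, and $\Tr(u^{p})=\Phi\Tr(u)$. Expand $A^{p^{i+1}}$ as a sum over words of length $p^{i+1}$ in the summands of $A$. The group $\Z/p^{i+1}\Z$ rotates these words and preserves their traces. Free orbits contribute $0$ modulo $p^{i+1}$. The remaining words are the $p$-fold repetitions of the words of length $p^{i}$. This proves the claim.

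It follows that $\Phi^{j}\Tr(A^{p^{m}})\equiv\Tr(A^{p^{m+j}})\pmod{p^{m+1}}$ for all $j$. The right side vanishes modulo $p^{m+1}$ for large $j$, and $\Phi$ is bijective.
\end{proof}

\begin{lemma}\label{finite}
Let $R$ be a finitely generated domain of characteristic $0$, and let $x_{1},\dots,x_{n}\in R^{\times}$ lie outside $\mu_{p^{\infty}}$. Then there is a homomorphism from $R$ to a finite field under which no $x_{i}$ has order a power of $p$ \textup{(}including $p^{0}$\textup{)}.
\end{lemma}

\begin{proof}
By Noether normalization, $R\otimes\Q$ is finite over a polynomial ring over $\Q$. The homomorphisms $R\to\overline{\Q}$ lying over rational points have images in number fields of bounded degree, and no non-zero element of $R$ is killed by all of them. Let $p^{a}$ bound the orders of the $p$-power roots of unity in these fields, and choose a homomorphism which does not kill $\prod_{i}(x_{i}^{p^{a}}-1)$. This reduces us to the case where $R$ lies in a number field $E$.

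Number the $x_{i}$ so that those of infinite order are $x_{1},\dots,x_{s}$. Choose a prime $\ell>\max(n,p)$ such that none of these is an $\ell$-th power in $E$. None is then an $\ell$-th power in $E'=E(\mu_{\ell})$. The Galois group of $E'(x_{1}^{1/\ell},\dots,x_{s}^{1/\ell})$ over $E'$ is an $\mathbb{F}_{\ell}$-vector space, so it is not a union of $s$ proper subspaces. Some element therefore moves all the $x_{i}^{1/\ell}$. By Chebotarev's theorem, there are infinitely many primes of $E'$ modulo which none of $x_{1},\dots,x_{s}$ is an $\ell$-th power, so that each has order divisible by $\ell$. At all but finitely many of these primes, $R$ is integral and the roots of unity $x_{s+1},\dots,x_{n}$ keep their orders.
\end{proof}

For a character $\zeta:Z\to k^{\times}$, let $\cX(\Gamma,\zeta)$ be the set of $\chi\in\cX$ with the following property. There is a non-zero map $\Ind_{B}^{G}\nu\to\Omega(\Gamma')$, where $\Gamma'\subseteq\Gamma$ has finite index and $\nu$ is an irreducible admissible representation of $M_{\emptyset}$ on which $\Lambda$ acts by $\chi$ and $Z$ acts by $\zeta$.

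\begin{theorem}\label{dense}
The set $\cX(\Gamma,\zeta)$ is Zariski dense in $\cX$.
\end{theorem}

\begin{proof}
Let $C$ be the prime-to-$p$ part of $Z$, and put
\[
\Lambda^{-}:=\{t\in\Lambda:|\beta(t)|\geq 1\text{ for all }\beta\in\Delta\}.
\]
Fix $t_{0}\in\Lambda^{-}$ for which all these inequalities are strict. Over $\overline{F}$, choose a maximal torus containing $\mathbf{S}$ and a Borel subgroup between this torus and $B$. Let $\varpi_{j}$ be the fundamental weights, and let $\rho_{j}$ be the corresponding algebraic representations over $\overline{F}$, written in bases of weight vectors. Let $\mathfrak{m}$ be the maximal ideal of the ring of integers of $\overline{F}$. Choose a compact open subgroup $K$ such that $\rho_{j}(K)\equiv 1\pmod{\mathfrak{m}}$ for all $j$, and which has an Iwahori decomposition $K=K^{-}K^{0}K^{+}$ with respect to $B$ satisfying $tK^{-}t^{-1}\subseteq K^{-}$ and $t^{-1}K^{+}t\subseteq K^{+}$ for $t\in\Lambda^{-}$. For $g\in\Lambda^{-}C$, the double coset $KgK$ acts on $K$-invariant vectors by
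\[
T_{g}v=\sum_{u\in K^{-}/gK^{-}g^{-1}}ugv,
\]
and $T_{g}T_{g'}=T_{gg'}$. This holds over any ring of coefficients.

\emph{Step 1: eigenvectors give principal series.} Suppose that $0\neq v\in\Omega(\Gamma')^{K}$ satisfies $T_{tz}v=\chi(t)\zeta(z)v$ for $t\in\Lambda^{-}$ and $z\in C$, and that $\chi(t_{0})\neq 0$. Then $\chi$ extends to a character of $\Lambda=\Lambda^{-}t_{0}^{\Z}$. The $T_{t}$ are Emerton's Hecke operators on the $K^{-}$-invariants, and $\Lambda K^{0}$ has finite index in $M_{\emptyset}$. So $v$ defines a non-zero vector of $\mathrm{Ord}_{\overline{B}}\,\Omega(\Gamma')$, which generates a finite dimensional representation of $M_{\emptyset}$. Let $\nu$ be an irreducible subrepresentation of it. Then $\Lambda$ acts on $\nu$ by $\chi$, and $Z$ acts by $\zeta$ because its $p$-part acts trivially. On admissible representations, $\mathrm{Ord}_{\overline{B}}$ is right adjoint to $\Ind_{B}^{G}$ (\cite{EmI}, and \cite{Vig} for our coefficients). Hence $\chi\in\cX(\Gamma,\zeta)$.

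\emph{Step 2: we may assume that every $T_{t}$, $t\in\Lambda^{-}$, has the eigenvalue $1$ on $\Omega(\Gamma)^{K}$.} Let $r=|\Delta|$. The Euler characteristic of $\Gamma$ is non-zero (\cite{Ser}, Section 3), and $H^{i}(\Gamma,\mathbb{C})=0$ for $i\neq 0,r$ by the theorem of Garland and Casselman (\cite{BW}, Chapter XIII). We may replace $\Gamma$ by a proper subgroup of finite index. Its Euler characteristic then has absolute value at least $2$, so $H^{r}(\Gamma,\mathbb{C})\neq 0$, and hence $H^{r}(\Gamma,k)\neq 0$. Now $\Gamma$ acts freely and cocompactly on the $r$-dimensional building of $G$. Thus $H^{r}(\Gamma,k)$ is the space of $\Gamma$-coinvariants of the top compactly supported cohomology of the building. The latter is the Steinberg representation, a quotient of $\Ind_{B}^{G}1$ (\cite{BS}, Section 5). So $\Ind_{B}^{G}1$ has a non-zero $\Gamma$-invariant linear form, and hence a non-zero map to $\Omega(\Gamma)$. The characteristic function of $BK=BK^{-}$ is fixed by $K$ and by all the $T_{t}$. It generates $\Ind_{B}^{G}1$, so its image in $\Omega(\Gamma)$ is non-zero.

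\emph{Step 3: separation of conjugacy classes.} Let $g\neq g'$ be in $\Lambda^{-}C$. Let $\gamma,\gamma'\in\Gamma$ be conjugate in $G$ to elements of $KgK$ and $Kg'K$ respectively. We claim that $\Gamma$ has a finite quotient in which the prime-to-$p$ parts of $\gamma$ and $\gamma'$ are not conjugate.

The matrix $\varpi_{j}(g)^{-1}\rho_{j}(g)$ is diagonal. Its diagonal entries are non-negative powers of $p$, and at least one equals $1$. By the choice of $K$, the matrix $\varpi_{j}(g)^{-1}\rho_{j}(\gamma)$ is conjugate to an integral matrix whose reduction is a non-zero idempotent. So the eigenvalues of $\rho_{j}(\gamma)$ of largest absolute value lie in $\varpi_{j}(g)(1+\mathfrak{m})$. The same holds for $\gamma'$ and $g'$.

Since $\mathbf{G}$ is simply connected, $\varpi_{j}(g)\neq\varpi_{j}(g')$ for some $j$. Each of these numbers is a power of $p$ times a root of unity of order prime to $p$, so they differ modulo $1+\mathfrak{m}$. Say $|\varpi_{j}(g)|\geq|\varpi_{j}(g')|$, and let $x$ be an eigenvalue of $\rho_{j}(\gamma)$ of largest absolute value. For every eigenvalue $x'$ of $\rho_{j}(\gamma')$, the ratio $x/x'$ lies outside $1+\mathfrak{m}$, and hence outside $\mu_{p^{\infty}}$. Apply Lemma \ref{finite} to these ratios, in the ring generated by the entries of $\rho_{j}(\Gamma)$ and the eigenvalues of $\rho_{j}(\gamma)^{\pm1}$ and $\rho_{j}(\gamma')^{\pm1}$. We obtain a representation of $\Gamma$ over a finite field. In it, the prime-to-$p$ part of $x$ is an eigenvalue of the prime-to-$p$ part of $\gamma$, but not of that of $\gamma'$. This proves the claim.

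\emph{Step 4: Hecke operators as matrices over $\Z[\Gamma]$.} Let $y_{1},\dots,y_{h}$ represent $\Gamma\backslash G/K$. For $g\in\Lambda^{-}C$, let $A(g)\in M_{h}(\Z[\Gamma])$ be the matrix whose $(i,j)$ entry is the sum of the finitely many $\gamma\in\Gamma$ with $y_{i}^{-1}\gamma y_{j}\in KgK$. Extend $A$ linearly to $\cO[\Lambda^{-}C]$. Let $\Gamma'$ be normal of finite index in $\Gamma$, and let $\Sigma=\Gamma/\Gamma'$. Since $\Gamma$ acts freely on $G/K$, the set $\Gamma'\backslash G/K$ consists of $h$ copies of $\Sigma$. On functions on this set, $T_{g}$ is given by $A(g)$ acting through the right regular representation of $\Sigma$. That representation of the group ring is faithful. So $A$ induces a ring homomorphism
\[
A_{\Sigma}:\cO[\Lambda^{-}C]\to M_{h}(\cO[\Sigma]),
\]
and $A_{\Sigma}(\varphi)$ is nilpotent modulo $p$ whenever $\varphi$ acts nilpotently on $\Omega(\Gamma')^{K}$.

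Let $\Gamma(g)$ be the support of $\sum_{i}A(g)_{ii}\in\Z[\Gamma]$. Its elements are conjugate in $G$ to elements of $KgK$. The sum of the coefficients of $\sum_{i}A(g)_{ii}$ is the trace of $T_{g}$ on the $\Z$-valued functions on $\Gamma\backslash G/K$, which we denote by $\tr T_{g}$.

\emph{Step 5: conclusion.} Suppose that a non-zero $f\in k[\Lambda]$ vanishes on $\cX(\Gamma,\zeta)$. Multiplying by a power of $t_{0}$, we may assume that $f\in t_{0}k[\Lambda^{-}]$. Choose a total order on $\Lambda$ compatible with the group law, and let $t_{1}$ be the largest element of the support of $f$. Replacing $f$ by a power, we may assume that every eigenvalue of $T_{t_{1}}$ on $\Omega(\Gamma)^{K}$ is $0$ or $1$. The integers $\tr T_{t_{1}}^{p^{m}}$ then converge $p$-adically to the algebraic multiplicity of the eigenvalue $1$. By Step 2,
\begin{equation}\label{limit}
\lim_{m\to\infty}\tr T_{t_{1}}^{p^{m}}\neq 0\quad\text{in }\Z_{p}.
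\end{equation}

Lift $f$ to $\tilde f\in\cO[\Lambda^{-}]$ with the same support, and put
\[
e:=|C|^{-1}\sum_{z\in C}[\zeta(z)]^{-1}z,\qquad\varphi:=e\tilde f.
\]
By Step 1, $\varphi$ kills every simultaneous eigenvector of $\Lambda^{-}C$ in $\Omega(\Gamma')^{K}$. So it acts nilpotently on this space, for every $\Gamma'$. Fix $n=p^{m}$, and write $\varphi^{n}=e\tilde f^{n}=\sum_{g\in\mathcal{S}}b_{g}g$ with $\mathcal{S}\subseteq\Lambda^{-}C$ finite. The coefficient $b$ of $t_{1}^{n}$ is a unit. By Step 3, we can choose $\Sigma$ such that, for all $g\neq g'$ in $\mathcal{S}$, elements of $\Gamma(g)$ and of $\Gamma(g')$ have non-conjugate prime-to-$p$ parts in $\Sigma$. Add the coefficients of $\Tr A_{\Sigma}(\varphi^{n})$ over the classes which come from $\Gamma(t_{1}^{n})$. Only the term $g=t_{1}^{n}$ contributes, and the sum is $b\tr T_{t_{1}}^{n}$. By Lemma \ref{cong}, it is divisible by $p^{m+1}$. This holds for every $m$, which contradicts \eqref{limit}.
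\end{proof}

\section{The supersingular subquotient and the main theorem}

Call $\chi\in\cX$ \emph{generic} if it is injective on the orbit $Wt_{\alpha}$ for each $\alpha\in\Delta$. The generic characters form a non-empty Zariski open subset of $\cX$. For generic $\chi$,
\begin{equation}\label{gen}
(w\chi)(t_{\alpha})=(w'\chi)(t_{\alpha})\iff w'\in W^{\alpha}w.
\end{equation}
In particular, the characters $w\chi$ are distinct. Given a generic $\chi$, we say that an irreducible admissible representation $\pi$ of a standard Levi subgroup has \emph{type} $w$ if $I(\pi)=\emptyset$ and $\omega_{\pi}=w\chi$. If $\nu$ is an irreducible admissible representation of $M_{\emptyset}$ on which $\Lambda$ acts by $w\chi$, then $\Delta(\nu)=\emptyset$ by \eqref{comm}. So $\Ind_{B}^{G}\nu$ is irreducible by \eqref{class}. These are all the representations of $G$ of type $w$.

\begin{theorem}\label{sub}
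Assume that $(\mathbf{G},F)\neq(SL_{2},\Qp)$. Let $V$ be an admissible representation of $G$ such that
\begin{enumerate}
\item $V_{N^{\alpha}}=0$ for all $\alpha\in\Delta$, and
\item $V$ has a subquotient $\Ind_{B}^{G}\nu$, where $\nu$ is irreducible admissible and $\Lambda$ acts on $\nu$ by a generic character $\chi$.
\end{enumerate}
Then $V$ has a supersingular subquotient $\pi$ such that, for some $\alpha\in\Delta$ and $w\in W$, the scalar $(w\chi)(t_{\alpha})$ is an eigenvalue of $t_{\alpha}$ on $H_{1}(N^{\alpha},\pi)$.
\end{theorem}

\begin{proof}
Property (1) passes to quotients. We may therefore assume that $V$ contains $\Ind_{B}^{G}\nu$. Dividing by a subrepresentation which is maximal among those meeting $\Ind_{B}^{G}\nu$ trivially, we may assume that it is the only irreducible subrepresentation of $V$. It has type $1$.

Say that an irreducible subquotient $\pi$ of $V$ is \emph{linked} if, for some $\alpha\in I(\pi)$, there is an irreducible subquotient $\tau$ of $H_{1}(N^{\alpha},\pi)$ such that $\omega_{\tau}$ is the restriction of some $w\chi$. Then $t_{\alpha}$ acts on $\tau$ by $(w\chi)(t_{\alpha})$. So it suffices to find a linked $\pi$ with $I(\pi)=\Delta$.

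\emph{Step 1: a linked subquotient exists.} Assume that there is none. We claim the following.
\begin{itemize}
\item[$(*)$] Let $\alpha\in\Delta$ and $w\in W$. Let $Y\neq 0$ be a subquotient of $V$ whose irreducible subrepresentations all have type $w$. Suppose that $\dim U_{\alpha}>1$, or that $Y$ has no subquotient of type $s_{\alpha}w$. Then $Y_{N^{\alpha}}\neq 0$, and every type occurring among the subquotients of $Y$ lies in $W^{\alpha}w$.
\end{itemize}
Put $N=N^{\alpha}$. The admissible representation $Y_{N}$ is the direct sum of the generalized eigenspaces of $t_{\alpha}$. Let $X$ be the one with eigenvalue $(w\chi)(t_{\alpha})$, and let $\iota:Y\to\Ind_{\Delta\sm\alpha}^{\Delta}X$ be adjoint to the projection $Y_{N}\to X$. An irreducible subrepresentation of $Y$ has the form $\pi=\Ind_{\Delta\sm\alpha}^{\Delta}\tau$ with $\tau$ of type $w$. It gives an exact sequence
\[
H_{1}(N,Y/\pi)\to\tau\to Y_{N}.
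\]
Suppose that the first map is non-zero. By Lemma \ref{dev}, $\tau$ is a subquotient of $H_{1}(N,\pi')$ for an irreducible subquotient $\pi'$ of $Y$. As $\pi'$ is not linked, $\alpha\notin I(\pi')$. By Proposition \ref{key} (2), $\pi'$ has type $s_{\alpha}w$, and $\dim U_{\alpha}=1$ because $s_{\alpha}w\chi\neq w\chi$. This is excluded by hypothesis. So $\tau$ injects into $Y_{N}$, and its image lies in $X$. Thus $Y_{N}\neq 0$, and $\iota$ is non-zero on $\pi$. Since $\pi$ was arbitrary, $\iota$ is injective. By (S), every type $w'$ occurring in $Y$ satisfies $(w'\chi)(t_{\alpha})=(w\chi)(t_{\alpha})$. Now $(*)$ follows from \eqref{gen}.

If $\dim U_{\alpha}>1$ for some $\alpha$, then $(*)$ for $Y=V$ contradicts (1). So $\dim U_{\alpha}=1$ for all $\alpha\in\Delta$, and $F=\Qp$. If $\Delta$ had one element, $\mathbf{G}$ would have a flag variety of dimension $1$, and so would be $SL_{2}$. Hence $|\Delta|\geq 2$. The relative root system is irreducible, so there are $\alpha,\beta\in\Delta$ with
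\[
s_{\alpha}s_{\beta}\neq s_{\beta}s_{\alpha}.
\]

Let $V_{1}$ be the largest subrepresentation of $V$ with no subquotient of type $s_{\alpha}$. It is non-zero. By $(*)$, the types occurring in $V_{1}$ lie in $W^{\alpha}$, and $(V_{1})_{N^{\alpha}}\neq 0$. So $V_{1}\neq V$. By maximality, all irreducible subrepresentations of $V/V_{1}$ have type $s_{\alpha}$.

Next, let $V_{2}/V_{1}$ be the largest subrepresentation of $V/V_{1}$ with no subquotient of type $s_{\beta}s_{\alpha}$. It is non-zero. Apply $(*)$ to it with the root $\beta$ and $w=s_{\alpha}$. The types occurring in $V_{2}/V_{1}$ lie in $W^{\beta}s_{\alpha}=W^{\beta}$, and $(V_{2}/V_{1})_{N^{\beta}}\neq 0$. So $V_{2}\neq V$, and all irreducible subrepresentations of $V/V_{2}$ have type $s_{\beta}s_{\alpha}$.

Since $s_{\beta}s_{\alpha}\notin W^{\alpha}\cup W^{\beta}$, it follows that $V_{2}$ is the largest subrepresentation of $V$ in which no type outside $W^{\alpha}\cup W^{\beta}$ occurs. This description is symmetric in $\alpha$ and $\beta$. Exchanging the two roots, we find that all irreducible subrepresentations of $V/V_{2}\neq 0$ also have type $s_{\alpha}s_{\beta}$. This is a contradiction.

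\emph{Step 2: enlarging the support.} Choose a linked $\pi$ whose support $(I,\sigma)$ has $|I|$ maximal. Then $I\neq\emptyset$, and $\omega_{\pi}$ is the restriction of some $w\chi$ by Proposition \ref{key} (1). Suppose that $I\neq\Delta$. There is then a root $\alpha\in\Delta\sm I$ which is not orthogonal to $I$, so $\alpha\notin\Delta(\sigma)$. By \eqref{class}, $\pi=\Ind_{\Delta\sm\alpha}^{\Delta}\tau$ for an irreducible admissible $\tau$ with support $(I,\sigma)$. Let $V'$ be a quotient of $V$ containing $\pi$. We have an exact sequence
\[
H_{1}(N^{\alpha},V'/\pi)\to\tau\to V'_{N^{\alpha}}=0.
\]
By Lemma \ref{dev}, $\tau$ is a subquotient of $H_{1}(N^{\alpha},\pi')$ for an irreducible subquotient $\pi'$ of $V$. Since $I(\tau)\not\subseteq\alpha^{\perp}$, Proposition \ref{key} shows that $I(\pi')\supseteq I\cup\{\alpha\}$. As $\omega_{\tau}=\omega_{\pi}$, the representation $\pi'$ is linked. This contradicts the maximality of $|I|$. Hence $I=\Delta$.
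\end{proof}

\begin{theorem}\label{simple}
Assume that $(\mathbf{G},F)\neq(SL_{2},\Qp)$, and let $\zeta$ be a character of $Z$. As $\Gamma'$ runs over the subgroups of finite index of $\Gamma$, infinitely many non-isomorphic supersingular representations with central character $\zeta$ occur as subquotients of the spaces $\Omega(\Gamma')$.
\end{theorem}

\begin{proof}
Suppose that only $\pi_{1},\dots,\pi_{s}$ occur. The representations $H_{1}(N^{\alpha},\pi_{i})$ are admissible. So the eigenvalues of $t_{\alpha}$ on $H_{1}(N^{\alpha},\pi_{i})$, for all $\alpha$ and $i$, form a finite set $\mathcal{E}$.

Let $\chi\in\cX(\Gamma,\zeta)$ be generic. The corresponding $\Ind_{B}^{G}\nu$ is irreducible. It therefore embeds in the direct summand $V$ of some $\Omega(\Gamma')$ on which the prime-to-$p$ part of $Z$ acts by $\zeta$. All irreducible subquotients of $V$ have central character $\zeta$. By \eqref{cusp}, Theorem \ref{sub} applies to $V$, and gives $(w\chi)(t_{\alpha})\in\mathcal{E}$ for some $w$ and $\alpha$. Thus $\cX(\Gamma,\zeta)$ lies in the union of the non-generic locus and finitely many hypersurfaces. This contradicts Theorem \ref{dense}.
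\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Now let $\mathbf{G}$ be any connected reductive group, and let $Z$ be the center of $G$. Write $\mathrm{SS}(G,\zeta)$ for the set of isomorphism classes in (1). Let $\widetilde{G}$ be the group of $F$-points of the simply connected cover of the derived group, let $j:\widetilde{G}\to G$ be the natural map, and let $\tilde\zeta$ be the pullback of $\zeta$ to the center of $\widetilde{G}$. We first compare $G$ with $\widetilde{G}$, much as in \cite{HKV}.

The subgroup $H=Z\cdot j(\widetilde{G})$ is open, normal and of finite index in $G$. Admissible representations of $H$ on which $Z$ acts by $\zeta$ are the same as admissible representations of $\widetilde{G}$ with central character $\tilde\zeta$. By Clifford theory, the relation ``$\tilde\pi$ is a summand of $\pi|_{H}$'', between the irreducible admissible representations of $\widetilde{G}$ and of $G$ with these central characters, has finite non-empty fibres in both directions. Parabolic subgroups $P=MN$ of $G$ correspond to those of $\widetilde{G}$, and $G=PH$. Hence
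\[
(\Ind_{P}^{G}X)|_{H}=\Ind_{P\cap H}^{H}X,\qquad\Ind_{H}^{G}\Ind_{P\cap H}^{H}X'=\Ind_{P}^{G}\Ind_{M\cap H}^{M}X'.
\]
Together with Lemma \ref{dev}, these show that $\pi$ is supersingular if and only if $\tilde\pi$ is. So $\mathrm{SS}(G,\zeta)$ is finite, respectively non-empty, if and only if $\mathrm{SS}(\widetilde{G},\tilde\zeta)$ is.

Write $\widetilde{G}=\prod_{i}G_{i}$ and $\tilde\zeta=\prod_{i}\zeta_{i}$, where $G_{i}=\mathbf{G}_{i}(F_{i})$ with $\mathbf{G}_{i}$ simply connected and absolutely almost simple over a finite extension $F_{i}$ of $F$. The irreducible admissible representations of a product of two groups are exactly the tensor products $\pi_{1}\otimes\pi_{2}$ of irreducible admissible representations, and the factors are unique. Indeed, given $\pi$, its invariants under an open pro-$p$ subgroup of the second group contain an irreducible admissible representation $\pi_{1}$ of the first. Since $\mathrm{End}(\pi_{1})=k$, we get $\pi=\pi_{1}\otimes\Hom(\pi_{1},\pi)$. Parabolic induction is compatible with tensor products, so $\pi_{1}\otimes\pi_{2}$ is supersingular if and only if both factors are. Therefore
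\[
\mathrm{SS}(\widetilde{G},\tilde\zeta)=\prod_{i}\mathrm{SS}(G_{i},\zeta_{i}).
\]

If $G_{i}$ is compact, its irreducible representations are all supersingular, and they factor through the finite quotient by an open normal pro-$p$ subgroup. Every central character occurs, as one sees by inducing from the center. So $\mathrm{SS}(G_{i},\zeta_{i})$ is finite and non-empty. The same is true if $G_{i}=SL_{2}(\Qp)$. Indeed, $GL_{2}(\Qp)$ has a finite non-zero number of supersingular representations with each central character (\cite{Bre03}), and we can apply the comparison above to $GL_{2}$. For every other factor, $\mathrm{SS}(G_{i},\zeta_{i})$ is infinite by Theorem \ref{simple}. Hence $\mathrm{SS}(G,\zeta)$ is finite if and only if each $G_{i}$ is compact or is $SL_{2}(\Qp)$. This is condition (2).
\end{proof}

\end{document}
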